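# Trace functions of quasi-lisse vertex operator algebras are congruence quasimodular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shan, Yan and Zhu proved that the monodromy of the elliptic coinvariants of a quasi-lisse vertex operator algebra factors through $SL_2(\mathbb Z)$. We prove that on the part generated by trace functions it extends to an algebraic representation of $SL_2(\mathbb C)\times SL_2(\mathbb Z/N)$. Every one-point trace function of every ordinary module is a weakly holomorphic quasimodular form of mixed weight on $\Gamma(N)$. No rationality, $C_2$-cofiniteness or self-duality is assumed. The main step is an unbounded denominators theorem for logarithmic vector-valued modular forms, which answers a question of Calegari, Dimitrov and Tang. An example shows that the result does not extend to the whole monodromy representation.

## 1. Introduction

### 1.1 Notation

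Put $\Gamma=SL_2(\mathbb Z)$, with the usual generators $S,T$. Write $\tau=x+iy\in\mathbb H$, $q^h=e^{2\pi ih\tau}$, $\Delta=\eta^{24}$ and $\mathcal M=\mathbb C[E_4,E_6]$. For a matrix $\gamma$ with bottom row $(c,d)$, put $J=c\tau+d$ and $f|_k\gamma=J^{-k}f(\gamma\tau)$. Groups act on spaces of functions from the right. Recall that
$$E_2(\gamma\tau)=J^2E_2(\tau)+\tfrac{6}{\pi i}cJ .$$
The Serre derivative in weight $k$ is $D=q\frac d{dq}-\frac k{12}E_2$. It raises the weight by 2.

For $\Gamma'\subset\Gamma$ of finite index, let $\mathcal Q(\Gamma')$ be the ring of finite sums $\sum g_iE_2^{r_i}$, where the $g_i$ are weakly holomorphic modular forms of integer weights on $\Gamma'$. These are the weakly holomorphic quasimodular forms of mixed weight.

A finite-dimensional representation $\rho$ of $\Gamma$ *splits* if $\rho(\gamma)=\alpha(\gamma)\beta(\gamma)$, where $\alpha$ is an algebraic representation of $SL_2(\mathbb C)$ and $\beta$ is a representation of $\Gamma$ with finite image commuting with $\alpha$. It has *congruence type* if in addition $\ker\beta$ is a congruence subgroup.

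In that case $\beta(T)$ is the semisimple part of $\rho(T)$, and we call its order $N$ the *level*. By (W) in §1.4, $\ker\beta\supset\Gamma(N)$. Hence
$$\rho\cong\bigoplus_n \operatorname{Sym}^n(\mathbb C^2)\otimes\sigma_n ,$$
where the $\sigma_n$ are representations of $SL_2(\mathbb Z/N)$. Congruence type is preserved by direct sums and tensor products. It passes to subquotients because $\Gamma$ is Zariski dense in $SL_2(\mathbb C)\times SL_2(\mathbb Z/N)$.

Let $V=\bigoplus_{n\ge0}V_n$ be a vertex operator algebra of central charge $c_V$. It is *quasi-lisse* if it is finitely strongly generated and its associated variety has finitely many symplectic leaves [AK]. An *ordinary* module is a module $M=\bigoplus_{n\ge 0}M_{h+n}$ with finite-dimensional $L_0$-eigenspaces $M_{h+n}$. Its trace functions are
$$Z_M(a)=\operatorname{tr}_M\,o(a)\,q^{L_0-c_V/24},\qquad a\in V,$$
where $o(a)$ is the weight-preserving mode of $a$.

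For quasi-lisse $V$, each $Z_M$ lies in the space $\mathcal B(V)$ of genus-one conformal blocks. This space is dual to the monodromy representation of [SYZ]; see §6. Let $\mathcal T(V)\subset\mathcal B(V)$ be the $\Gamma$-subrepresentation generated by all the $Z_M$.

### 1.2 Previous results

* For rational $C_2$-cofinite $V$, the $Z_M$ span $\mathcal B(V)$ [Zh, DLM]. If $V$ is also self-dual and of CFT type, Dong, Lin and Ng proved that the kernel of this representation is a congruence subgroup [DLN].
* For $C_2$-cofinite $V$, Miyamoto [Mi1] and Gui–Zhang [GZ] described $\mathcal B(V)$ by pseudo-traces.
* For quasi-lisse $V$, Arakawa and Kawasetsu proved that characters satisfy modular linear differential equations [AK]. Rastelli and Rayhaun used this to prove rationality of the central charge [RR]. Shan, Yan and Zhu proved that the monodromy factors through $\Gamma$ [SYZ, Theorem 4.4]. Under further finiteness and semisimplicity hypotheses, Arakawa, van Ekeren and Li proved Jacobi invariance of charged trace functions [AvEL].
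* Quasimodularity of characters has been established or conjectured for particular families; see [AK, BSR, PP, Mil, AKM] and the introduction of [AvEL].
* Calegari, Dimitrov and Tang proved that a component of a vector-valued modular form with integer Fourier coefficients is a congruence modular form, *provided that $T$ acts semisimply* [CDT, §7.3]. They posed the logarithmic case as [CDT, Question 7.4.3].

The logarithmic case is the one needed for quasi-lisse algebras. For instance, the character of $L_{-2}(D_4)$ is $q\frac{dE_4}{dq}/(240\eta^{10})$ [AK], and its modular transforms involve $\log q$.

### 1.3 New results

**Theorem A.** *Let $V$ be a quasi-lisse vertex operator algebra. Then $\mathcal T(V)$ has congruence type; in particular it is completely reducible. If $N$ is its level, then*
$$Z_M(a)\in\mathcal Q(\Gamma(N))$$
*for every ordinary module $M$ and every $a\in V$.*

If $T$ acts semisimply on $\mathcal T(V)$, it follows that $\Gamma(N)$ acts trivially. In particular, the whole monodromy representation of any rational $C_2$-cofinite $V$ has congruence kernel, with no self-duality or CFT-type assumption. In general $\mathcal T(V)$ cannot be replaced by $\mathcal B(V)$, even for $C_2$-cofinite $V$ (§7).

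Call a holomorphic function on $\mathbb H$ *moderate* if, for some $A$, it is $O(e^{Ay})$ as $y\to\infty$ in every bounded vertical strip. For $k\in\mathbb Z$, let $\mathcal F_k$ be the space of holomorphic $f$ such that
$$W_f=\operatorname{span}\{f|_k\gamma:\gamma\in\Gamma\}$$
is finite-dimensional and consists of moderate functions. These $f$ are the components of logarithmic vector-valued modular forms [KM], with poles allowed at the cusp.

**Theorem B.** *Let $f=\sum_{n\ge n_0}a_nq^{n/\ell}\in\mathcal F_k$. Suppose that the $a_n$ lie in a finitely generated additive subgroup of $\mathbb C$. Then $W_f$ has congruence type, and $f\in\mathcal Q(\Gamma(N))$, where $N$ is the level of $W_f$.*

The case $a_n\in\mathbb Z$ answers the question of Calegari, Dimitrov and Tang affirmatively.

The key to Theorem B is a bound on transcendence degree. Call a series $f\in\mathbb Z[[q]]$, convergent for $|q|<1$, *tame* if there are positive integers $A,L,d$ such that:

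* **(G)** $|f(\tau)|\le(2/y)^A$ for $0<y\le1$;
* **(U)** for each $w\in\mathbb H$, the function $n\mapsto f\big(-1/(w+Ln)\big)$ on $\mathbb Z$ is a polynomial of degree at most $d$.

**Theorem C.** *Any four tame series are algebraically dependent over $\mathbb Q$. Consequently every tame series is algebraic over $\mathbb Q(E_2,E_4,E_6)$.*

### 1.4 Results used

We use Siegel's lemma, the algebraic independence of $E_2,E_4,E_6$ over $\mathbb C$, and the following theorems. The vertex-algebraic inputs are stated in §§6–7.

**(UD)** [CDT, Theorem 1.0.1]. A weakly holomorphic modular form of integer weight on a finite-index subgroup of $\Gamma$, with expansion in $\mathbb Z[[q^{1/\ell}]]$, is modular for a congruence subgroup.

**(GF)** (Chudnovsky, André, Katz; see [An, DGS]). Let $g\in\mathbb Q[[z]]$ converge near $0$ and satisfy a nonzero linear differential equation over $\mathbb Q(z)$. Suppose that $g(bz)\in\mathbb Z[[z]]$ for some integer $b\geq 1$. Then the minimal differential operator of $g$ has only regular singularities, with rational exponents.

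**(W)** (Wohlfahrt [Wo]; see also the appendix of [DLN]). A normal congruence subgroup of $\Gamma$ containing $T^N$ contains $\Gamma(N)$.

**(N)** (Nagata). If $R$ is a domain finitely generated over $\mathbb Z$, its integral closure in its fraction field is a finite $R$-module.

## 2. Proof of Theorem C

The auxiliary function is of the kind used by Nesterenko [Ne]. The principle that local monodromy at another cusp improves the Cauchy estimate comes from [CDT], where that monodromy is finite. We obtain an improvement for unipotent monodromy by interpolating along horocycles.

Suppose that $f_1,\dots,f_4$ are tame and algebraically independent. We may use the same $A,L,d$ for all four. The constants $C_i$ below depend only on these data. Let $r$ be a large even integer.

**Step 1: an auxiliary function.** Each of the $r^4$ monomials $f_1^{e_1}\cdots f_4^{e_4}$, with $0\le e_i<r$, is bounded by $(2/y)^{4Ar}$ for $y\le1$. By Cauchy's estimate at $y=r^{-4}$, its first $r^4$ coefficients are at most $e^{2\pi}(2r^4)^{4Ar}$ in absolute value.

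Apply Siegel's lemma with $r^4/2$ equations in $r^4$ unknowns. It gives a nontrivial integer combination $F$ of these monomials, vanishing to order at least $r^4/2$, such that
$$\log|F(\tau)|\le C_1r\log(r/y)\qquad(0<y\le1).$$
By algebraic independence $F\neq0$. Write $F=q^mG$, where $G(0)$ is a nonzero integer and $m\ge r^4/2$. The maximum principle on the disc $|q|\le e^{-2\pi/m}$ gives, with $E=C_2r\log m$,
$$\log|G|\le E,\qquad \log|F|\le E-2\pi my\qquad(y\ge1/m).\tag{1}$$

**Step 2: a better bound on a short arc.** Put
$$K=4dr,\qquad H=LK,\qquad y_0=\frac1{25H},\qquad I=\Big[\frac1{5H},\frac2{5H}\Big].$$
For large $r$ we have $y_0\ge1/m$. Let $\tau=x+iy_0$ with $x\in I$, and put $w=-1/\tau$. Since $1/(25H^2)\le|\tau|^2\le1/(5H^2)$, we have
$$H/5\le\operatorname{Im}w\le H,\qquad -5H\le\operatorname{Re}w<0.$$
Choose the integer $n_0\in[0,5K]$ with $\operatorname{Re}w+Ln_0\in(-L,0]$. For $0\le i\le K$, the point $w_i=w+L(n_0+i)$ satisfies $|\operatorname{Re}w_i|\le H$. Hence
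$$\operatorname{Im}(-1/w_i)\ge\frac{H/5}{2H^2}=\frac1{10H}.$$

By (U), $P(n)=F(-1/(w+Ln))$ is a polynomial of degree at most $K$. By (1),
$$|P(n_0+i)|\le\exp\Big(E-\frac{2\pi m}{10H}\Big)\qquad(0\le i\le K).$$
Lagrange interpolation expresses $F(\tau)=P(0)$ through these values. The absolute values of the interpolation coefficients have sum
$$\sum_{i=0}^K\prod_{l\ne i}\frac{n_0+l}{|i-l|}\le(6K)^K\,\frac{2^K}{K!}\le(12e)^K\le e^{4K}.$$
Therefore, for $x\in I$,
$$\log|G|\le E+4K-\frac{2\pi m}{10H}+\frac{2\pi m}{25H}\le E+4K-\frac m{3H}\quad\text{at }\tau=x+iy_0.\tag{2}$$

**Step 3: conclusion.** Apply Jensen's inequality on the circle $|q|=e^{-2\pi y_0}$. Use (2) for $x\in I$ and (1) elsewhere. This gives
$$0\le\log|G(0)|\le E+\frac1{5H}\Big(4K-\frac m{3H}\Big)\le E+1-\frac m{15H^2}.$$
Thus
$$m\le C_3r^3\log m\le C_3(2m)^{3/4}\log m .$$
This is false for large $r$, because $m\ge r^4/2$. The first assertion follows.

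The series $E_2,E_4,E_6$ satisfy (G) because their coefficients grow polynomially. They satisfy (U) by their transformation laws. Since they are algebraically independent, the second assertion follows from the first. ∎

## 3. Four lemmas on $\mathcal F_k$

**Lemma 3.1.** *A holomorphic function $f$ lies in $\mathcal F_k$ if and only if it satisfies, in weight $k$, an equation*
$$D^nf+\sum_{i<n}g_iD^if=0,\qquad g_i\in\mathcal M\text{ of weight }2(n-i).\tag{3}$$

*Proof.* The solutions of (3) form a finite-dimensional space stable under $|_k$. As an equation in $\tau$, (3) has constant leading coefficient, and its other coefficients are bounded for $y\ge1$. So its solutions are moderate, by Gronwall's inequality.

Conversely, let $0\ne f\in\mathcal F_k$. Let $\mathbf f$ be a column vector whose $s$ entries form a basis of $W_f$. The Wronskian $w=\det(\mathbf f,D\mathbf f,\dots,D^{s-1}\mathbf f)$ is nonzero. Cramer's rule gives
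$$wD^n\mathbf f=\sum_{i<s}w_{n,i}D^i\mathbf f .$$
The determinants $w$ and $w_{n,i}$ are modular of integer weight with a common character of $\Gamma$, whose order divides 12. By Cauchy's estimates they are $O(e^{A'y})$, with $A'$ independent of $n$. So for some $B$ independent of $n$, both $\Delta^Bw^{12}$ and $\Delta^Bw^{11}w_{n,i}$ lie in $\mathcal M$.

Thus $\sum_n\mathcal M D^n\mathbf f$ is contained in a finitely generated $\mathcal M$-module. Since $\mathcal M$ is noetherian, some $D^n\mathbf f$ lies in $\sum_{i<n}\mathcal MD^i\mathbf f$. Taking the component of weight $k+2n$ gives (3). ∎

Part (b) of the next lemma is the argument of Anderson–Moore [AM]; compare [RR].

**Lemma 3.2.** *Let $f=q^h\sum_{n\ge0}a_nq^{n/\ell}\in\mathcal F_k$, with $h\in\mathbb C$.*

(a) *For $\sigma\in\operatorname{Aut}(\mathbb C)$, the series $f^\sigma=q^{\sigma(h)}\sum\sigma(a_n)q^{n/\ell}$ converges on $\mathbb H$ and lies in $\mathcal F_k$.*

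(b) *If $f\ne0$ and all the $a_n$ are rational, then $h\in\mathbb Q$.*

*Proof.* (a) The series $E_2,E_4,E_6$ have rational coefficients, so $f^\sigma$ formally solves the $\sigma$-conjugate of (3). This equation has a regular singular point at $q=0$ and no other singularity in $|q|<1$. Hence $f^\sigma$ converges, and Lemma 3.1 applies.

(b) Otherwise, choose $\sigma$ with $\delta=\sigma(h)-h\ne0$. Then $f^\sigma/f=q^\delta$. All the functions
$$\varphi_n=\exp\big(-2\pi i\delta/(\tau+n)\big)=\frac{f^\sigma|_kST^n}{f|_kST^n},\qquad n\in\mathbb Z,$$
lie in the field generated by $W_f$ and $W_{f^\sigma}$. This field has finite transcendence degree over $\mathbb C$. But the $\varphi_n$ are algebraically independent, since $\varphi_n$ has an essential singularity at $-n$, where the others are holomorphic. ∎

**Lemma 3.3.** *If $f\in\mathcal F_0\cap q^h\mathbb Z[[q]]$ with $h\in\mathbb Q$, then the eigenvalues of $T$ on $W_f$ are roots of unity.*

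*Proof.* Put $z=1/j$, so that $q/z\in1+z\mathbb Z[[z]]$. Then $f=z^hg(z)$, where $g\in\mathbb Q[[z]]$ converges near $0$. If $b$ is the denominator of $h$, then $b^{2n}\binom hn\in\mathbb Z$, and so $g(b^2z)\in\mathbb Z[[z]]$.

We have $q\,dz/dq=zE_6/E_4$. Thus dividing (3) by $(E_6/E_4)^n$ gives a linear differential equation over $\mathbb C(z)$. So $g$ also satisfies such an equation. Having rational coefficients, it satisfies one over $\mathbb Q(z)$.

Conjugate the minimal operator of $g$ by $z^h$. By (GF), we obtain an operator over $\mathbb Q(z)$ that kills $f$ and is regular singular at $0$, with rational exponents. Its pullback to $\mathbb H$ commutes with $\Gamma$, so it kills $W_f$. On $W_f$, the element $T$ acts as the local monodromy at $z=0$. ∎

The next estimate is of the type proved by Knopp and Mason.

**Lemma 3.4.** *Let $f\in\mathcal F_0$, and suppose that the eigenvalues of $T$ on $W_f$ are roots of unity. For every sufficiently large integer $B$ there is an $A$ such that $|\Delta^Bf|\le(2/y)^A$ for $|x|\le\frac12$ and $0<y\le1$.*

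*Proof.* Let $\mathbf f$ and $s$ be as in Lemma 3.1. The hypothesis gives $\|\mathbf f(ST^n\tau)\|\le C(1+|n|)^s\|\mathbf f(\tau)\|$.

Suppose that $|x|\le\frac12$ and $y<\frac12$. Write $\tau=ST^n\tau_1$, with $\tau_1=x_1+iy_1$ and $|x_1|\le\frac12$. Then
$$y_1/y=|\tau|^{-2}\ge2,\qquad 1+|n|\le\tfrac32+|\tau|^{-1}\le2y_1/y .$$
So $\|\mathbf f(\tau)\|\le(y_1/y)^{A_0}\|\mathbf f(\tau_1)\|$ for a constant $A_0$. Since $y^6|\Delta|$ is $\Gamma$-invariant, the function
$$\psi=y^{A_0}\,(y^6|\Delta|)^B\,\|\mathbf f\|$$
satisfies $\psi(\tau)\le\psi(\tau_1)$. Finitely many such steps reach the region $|x|\le\frac12$, $y\ge\frac12$. There $\psi$ is bounded if $B$ is large. Hence $\psi$ is bounded on the whole strip. ∎

## 4. Proof of Theorem B

Write $\rho$ for the action of $\Gamma$ on $W_f$, so that $u\rho(\gamma)=u|_k\gamma$.

**Lemma 4.1.** *If $f\in\mathcal F_0$ is algebraic over $\mathbb C(E_2,E_4,E_6)$, then $\rho$ splits.*

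*Proof.* Let $P(f,E_2,E_4,E_6)=0$, with $P$ a nonzero polynomial. Let $\mathbf G\subset SL_2(\mathbb C)\times GL(W_f)$ be the Zariski closure of $\{(\gamma,\rho(\gamma)):\gamma\in\Gamma\}$. For fixed $\tau$, the equation
$$P\big((fg)(\tau),\ J^2E_2(\tau)+\tfrac6{\pi i}cJ,\ J^4E_4(\tau),\ J^6E_6(\tau)\big)=0$$
is polynomial in $(\gamma,g)$. It holds at each $(\gamma,\rho(\gamma))$, and therefore on $\mathbf G$.

Let $\mathbf K$ be the kernel of the surjection $\mathbf G\to SL_2(\mathbb C)$. For $g\in\mathbf K$, the function $fg$ is a root of the nonzero polynomial $P(X,E_2,E_4,E_6)$. So the $\mathbf K$-orbit of $f$ is finite, and the identity component $\mathbf K^0$ fixes $f$. Being normal in $\mathbf G$, it fixes all of $W_f$. Hence $\mathbf K$ is finite.

Since $SL_2(\mathbb C)$ is simply connected, $\mathbf G^0\to SL_2(\mathbb C)$ is an isomorphism. Write its inverse as $g\mapsto(g,\alpha(g))$. The connected group $\mathbf G^0$ centralizes the finite normal subgroup $\mathbf K$. So $\beta(\gamma)=\alpha(\gamma)^{-1}\rho(\gamma)\in\mathbf K$ gives the splitting. ∎

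The next lemma is a form of the Kuga–Shimura description of symmetric-power-valued forms [KS].

**Lemma 4.2.** *Suppose that $f\in\mathcal F_k$ has a positive integer period and that $\rho=\alpha\beta$ splits. Then $f\in\mathcal Q(\ker\beta)$.*

*Proof.* Put $e=-\frac{\pi i}6E_2$, so that $e(\gamma\tau)=J^2e(\tau)-cJ$. Define
$$\Pi(\tau)=\begin{pmatrix}\tau&\tau e-1\\1&e\end{pmatrix}\in SL_2(\mathbb C),\qquad t(\lambda)=\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix}.$$
Then $\Pi(\gamma\tau)=\gamma\,\Pi(\tau)\,t(J)^{-1}$. For $u\in W_f$ and $g\in SL_2(\mathbb C)$, let $\Psi_u(g,\tau)$ be the value at $\tau$ of the element $u\,\alpha(g\Pi(\tau)^{-1})$ of $W_f$. Substitution gives
$$\Psi_u(g,\gamma\tau)=J^k\,\Psi_{u\beta(\gamma)}(g\,t(J),\tau).$$

Choose a basis $p_i$ of the space of matrix coefficients of $\alpha$ such that $p_i(g\,t(\lambda))=\lambda^{k_i}p_i(g)$. Write $\Psi_u=\sum_ip_i(g)\psi_{u,i}(\tau)$. Each $\psi_{u,i}$ lies in $\mathbb C[\tau,E_2]\,W_f$, so it is holomorphic and moderate. Moreover
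$$\psi_{u,i}|_{k+k_i}\gamma=\psi_{u\beta(\gamma),i}\qquad(\gamma\in\Gamma).$$
Thus each $\psi_{u,i}$ is a weakly holomorphic modular form on $\ker\beta$.

Now $f(\tau)=\Psi_f(\Pi(\tau),\tau)=\sum_\nu\tau^\nu f_\nu(\tau)$, with $f_\nu\in\mathcal Q(\ker\beta)$. The functions $f$ and $f_\nu$ have a common period. This forces $f=f_0$. ∎

**Lemma 4.3.** *If $f\in\mathcal Q(\Gamma')$ for a finite-index subgroup $\Gamma'$, and $f\in\mathbb Z((q^{1/\ell}))$, then $f\in\mathcal Q(\Gamma(N'))$ for some $N'$.*

*Proof.* We may assume $\Gamma'\subset\Gamma(12)$. Then $\eta^2$ is a form of weight one on $\Gamma'$ with no zeros in $\mathbb H$. So we can write $f$ as a finite sum
$$f=\sum_{r\ge0,\ s\in\mathbb Z}u_{r,s}E_2^r\eta^{2s}.\tag{4}$$
Here the $u_{r,s}$ are modular functions on $\Gamma'$ that are holomorphic on $\mathbb H$, hence integral over $\mathbb C[j]$. After enlarging $\ell$, all these series lie in $\mathbb C((t))$, where $t=q^{1/\ell}$.

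The functions $j,E_2,\eta^2$ are algebraically independent, because $E_4^3=j\eta^{24}$ and $E_6^2=(j-1728)\eta^{24}$. So the monomials in (4) are linearly independent over the algebraic closure of $\mathbb C(j)$.

Apply $\sigma\in\operatorname{Aut}(\mathbb C)$ to the coefficients in (4). The series $u_{r,s}^\sigma$ are again algebraic over $\mathbb C(j)$, so $u_{r,s}^\sigma=u_{r,s}$. Thus $u_{r,s}\in\mathbb Q((t))$. Applying a $\mathbb Q$-linear projection $\mathbb C\to\mathbb Q$ to a monic equation shows that $u_{r,s}$ is integral over $\mathbb Q[j]$.

Let $\Omega$ be a finite Galois extension of $\mathbb Q(j)$ containing all the $u_{r,s}$. Then $\Omega(E_2,\eta^2)$ is Galois over $\mathbb Q(j,E_2,\eta^2)$, with the same group. By (4), an element of this group that fixes $f$ fixes every $u_{r,s}$. Therefore
$$u_{r,s}\in\mathbb Q(j,E_2,\eta^2,f)\subset\operatorname{Frac}\mathcal R,\qquad \mathcal R=\mathbb Z[[t]][t^{-1}]\otimes\mathbb Q .$$
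The ring $\mathcal R$ is a localization of the factorial ring $\mathbb Z[[t]]$, so it is integrally closed. It contains $\mathbb Q[j]$. Hence $u_{r,s}\in\mathcal R$.

Now apply (UD) to a suitable integer multiple of $\Delta^Bu_{r,s}$, with $B$ large. It shows that each $u_{r,s}$ is modular for a congruence subgroup. ∎

**Proof of Theorem B.** It suffices to show that $W_f$ has congruence type, since Lemma 4.2 then gives $f\in\mathcal Q(\Gamma(N))$. The elements of $\mathcal F_k$ with this property form a vector space.

*Reduction.* Let $c_1,\dots,c_s$ be a $\mathbb Z$-basis of the group generated by the $a_n$. Write $f=\sum c_if_i$, with $f_i\in\mathbb Z((q^{1/\ell}))$.

The vectors $(\sigma c_1,\dots,\sigma c_s)$, for $\sigma\in\operatorname{Aut}(\mathbb C)$, span $\mathbb C^s$. Indeed, their annihilator is stable under $\operatorname{Aut}(\mathbb C)$, hence defined over $\mathbb Q$, hence zero. So each $f_i$ is a linear combination of the $f^\sigma$, and lies in $\mathcal F_k$ by Lemma 3.2(a).

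Linear combinations of the translates $f_i(\tau+n)$ separate the exponents modulo $\mathbb Z$. Multiplication by $\eta^{-2k}$ reduces the weight to zero and twists the representation by a congruence character. So we may assume
$$f\in\mathcal F_0\cap q^h\mathbb Z[[q]],\qquad h\in\mathbb Q .$$

*Quasimodularity.* By Lemma 3.3, some $T^L$ acts unipotently on $W_f$. Hence
$$f\big(-1/(w+Ln)\big)=\big(f\rho(S)\rho(T^L)^n\big)(w)$$
is a polynomial in $n$ of degree less than $\dim W_f$. Let $b$ be the denominator of $h$. Together with Lemma 3.4, this shows that $(\Delta^Bf)^b$ is tame for large $B$.

By Theorem C, $f$ is algebraic over $\mathbb Q(E_2,E_4,E_6)$. Lemmas 4.1–4.3 now give a splitting $\rho=\alpha\beta$ and an expression $f=\sum g_iE_2^{r_i}$, where $g_i$ has weight $k_i$ on some $\Gamma(N')$.

*The kernel of $\beta$.* Fix $\tau$. The expression
$$\sum_iJ^{k_i}g_i(\tau)\big(J^2E_2(\tau)+\tfrac6{\pi i}cJ\big)^{r_i}$$
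is a regular function of $\gamma$ on the open subset $J\ne0$ of $SL_2(\mathbb C)$. On $\Gamma(N')$ it equals $(f\rho(\gamma))(\tau)$. It therefore agrees with $(f\alpha(\gamma))(\tau)$ on the Zariski dense subgroup $\Gamma(N')\cap\ker\beta$, and hence wherever $J\neq0$.

Thus $f\beta(\gamma)=f$ for all $\gamma\in\Gamma(N')$. The vectors fixed by $\beta(\Gamma(N'))$ form a subspace stable under $\alpha$ and $\beta$. This subspace contains $f$, so it is all of $W_f$. ∎

**Corollary 4.4.** *Let $f=q^h\sum_{n\ge0}a_nq^{n/\ell}\ne0$, with $a_n\in\mathbb Z$ and $h\in\mathbb C$. Suppose that $f$ satisfies an equation (3) of integer weight $k$, where the $g_i$ are now holomorphic modular forms on some finite-index subgroup. Then $f\in\mathcal Q(\Gamma(N))$ for some $N$.*

*Proof.* Each $f|_k\gamma$ satisfies one of finitely many equations of this kind. So $f\in\mathcal F_k$, as in Lemma 3.1. Apply Lemma 3.2(b) and Theorem B. ∎

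This applies, for example, to supercharacters and Schur indices that satisfy twisted modular differential equations, as in [Li].

## 5. Integrality of traces

Characters have integer coefficients. To treat all one-point functions we need the following result. It does not require $V$ to be defined over a number field.

**Proposition 5.1.** *Let $V$ be finitely strongly generated, let $M$ be a simple ordinary module with lowest weight $h$, and let $a\in V$. Then the numbers $\operatorname{tr}_{M_{h+n}}o(a)$, for $n\ge0$, generate a finitely generated additive group.*

*Proof.* Let $a^1,\dots,a^s$ be homogeneous strong generators, of weights $w_1,\dots,w_s$. Then $V$ is spanned by the *monomials*
$$u=a^{i_1}_{(-n_1)}\cdots a^{i_r}_{(-n_r)}\mathbf 1,\qquad n_l\ge1 .$$
It suffices to treat one monomial $a=u$. The iterate formula for modes gives the following fact.

$(*)$ For $v\in M$, any vector $u_{(n)}v$ is a finite $\mathbb Z$-linear combination of vectors obtained by applying to $v$ one mode of each of $a^{i_1},\dots,a^{i_r}$, in some order.

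**Step 1: a graded ring of coefficients.** Only finitely many products $a^i_{(n)}a^j$ with $n\ge0$ are nonzero. Write each as a linear combination of monomials of the same conformal weight. Let $r_0$ bound the lengths of these monomials. Put
$$d_i=(r_0+1)w_i+1,\qquad d(u)=d_{i_1}+\dots+d_{i_r}.$$
A monomial $u'$ occurring in $a^i_{(n)}a^j$ satisfies
$$d(u')\le(r_0+1)(w_i+w_j-1)+r_0<d_i+d_j.\tag{5}$$

Fix a basis $v_1,\dots,v_e$ of $M_h$. Let $\Sigma\subset\mathbb C$ be the finite set consisting of $1$, the coefficients of the linear combinations above, and the matrix entries of the $o(a^i)$ on $M_h$. Put
$$\mathbb K=\mathbb Q(\Sigma),\qquad R=\mathbb Z[\kappa t:\kappa\in\Sigma]\subset\mathbb C[t],$$
where $t$ is an indeterminate. The ring $R$ is graded, its degree-zero part is $\mathbb Z$, and its fraction field is $\mathbb K(t)$.

**Step 2: a stable finite module.** On $M[t]$ put $b^i_n=t^{d_i}a^i_{(n+w_i-1)}$. This operator lowers conformal weight by $n$. A *word* is a vector $b^{i_1}_{n_1}\cdots b^{i_r}_{n_r}v_j$, and its *degree* is $\sum d_{i_l}$. Let $\Lambda$ be the $R$-span of all words. By $(*)$, it is stable under $t^{d(u)}o(u)$.

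We claim that $\Lambda$ is spanned by the words with all $n_l<0$. We argue by induction on the degree. By the commutator formula, $(*)$ and (5), exchanging two adjacent operators changes a word by an $R$-linear combination of words of smaller degree. So an operator $b^i_n$ with $n\ge0$ can be moved to the right end. There it kills $v_j$ if $n>0$. If $n=0$, it sends $v_j$ into $\sum_l Rv_l$, which lowers the degree. This proves the claim.

Hence $\Lambda\cap M_{h+n}[t]$ is a finite $R$-module. It spans $M_{h+n}\otimes\mathbb C(t)$, since $M_h$ generates $M$. So $t^{d(u)}o(u)$ satisfies a monic polynomial over $R$ on this space. Put $c_n=\operatorname{tr}_{M_{h+n}}o(u)$. It follows that $t^{d(u)}c_n$ is integral over $R$.

**Step 3: $c_n\in\mathbb K$.** Let $M^{\mathbb K}\subset M$ be the $\mathbb K$-span of the words, evaluated at $t=1$. It spans $M$ over $\mathbb C$. It is stable under $o(u)$ and under the modes of the generators. By Step 2, its lowest weight space is $\bigoplus\mathbb Kv_j$.

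Suppose that $\sum\lambda_im_i=0$, with $\lambda_i\in\mathbb C$ and with $m_i\in M^{\mathbb K}_{h+n}$ linearly independent over $\mathbb K$. Let $\pi:\mathbb C\to\mathbb K$ be any $\mathbb K$-linear map, and put $m=\sum\pi(\lambda_i)m_i$.

Let $X$ be a product of generator modes that lowers weight by $n$. Then $Xm_i\in\bigoplus\mathbb Kv_j$ and $\sum\lambda_iXm_i=0$, so $Xm=0$. Thus the submodule generated by $m$ meets $M_h$ trivially. By simplicity $m=0$. As $\pi$ was arbitrary, all the $\lambda_i$ vanish. So $M^{\mathbb K}$ is a $\mathbb K$-form of $M$, and $c_n\in\mathbb K$.

**Step 4: conclusion.** The elements $t^{d(u)}c_n$ lie in the integral closure of $R$ in its fraction field. By (N), the $R$-module they generate is generated by finitely many of them. Its component of degree $d(u)$ is $t^{d(u)}\sum_n\mathbb Zc_n$. This is therefore a finitely generated group. ∎

## 6. Proof of Theorem A

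We recall the following from [Zh, AK], in the formulation of [SYZ, Propositions 3.3, 3.4, 5.1, 5.4, 5.5].

Give $V$ Zhu's square-bracket structure and grading. The module of elliptic coinvariants $C$ is the graded quotient of $\mathcal M\otimes V$ by the $\mathcal M$-span of the elements
$$a_{[0]}b,\qquad \operatorname{Res}_z\wp(z,\tau)Y[a,z]b\qquad(a,b\in V).$$
It carries an operator $D$ of degree 2 with $D(gm)=(Dg)m+gDm$ for $g\in\mathcal M$. If $V$ is quasi-lisse, then $C$ is finitely generated over $\mathcal M$.

A *block* is an $\mathcal M$-linear map $\phi:C\to\operatorname{Hol}(\mathbb H)$ such that $\phi(Dm)=D\phi(m)$, in weight $k$, for $m\in C_k$. The blocks form the space $\mathcal B(V)$, on which $\Gamma$ acts by $(\phi\gamma)(m)=\phi(m)|_k\gamma$. For quasi-lisse $V$ and ordinary $M$, the map $Z_M$ is a block.

**Proof of Theorem A.** Let $m\in C_k$. Since $C$ is noetherian, there is a homogeneous relation $D^nm+\sum_{i<n}g_iD^im=0$. So the functions $\phi(m)$, for $\phi\in\mathcal B(V)$, all satisfy the same equation (3). Hence $\phi(m)\in\mathcal F_k$. Since $C$ is finitely generated, $\mathcal B(V)$ is finite-dimensional.

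Take $m=\mathbf 1$. The indicial equation shows that the lowest weights of nonzero ordinary modules lie in a fixed finite set. Every nonzero subquotient of an ordinary module therefore has a weight in this set. It follows that ordinary modules have finite length. Traces are additive, so $\mathcal T(V)$ is generated by the blocks $Z_{M^1},\dots,Z_{M^p}$ of finitely many simple modules.

Let $M$ be simple, with lowest weight $h$. Its character has integer coefficients, so $h-c_V/24\in\mathbb Q$ by Lemma 3.2(b). By Proposition 5.1, Theorem B therefore applies to $Z_M(a)$ for every $a$ that is homogeneous for the square-bracket grading.

Choose such elements $a_1,\dots,a_s$ whose classes generate $C$. The map $\phi\mapsto(\phi(a_i))_i$ is an equivariant embedding
$$\mathcal T(V)\hookrightarrow\bigoplus_{i=1}^s\ \sum_{l=1}^pW_{Z_{M^l}(a_i)} .$$
The target has congruence type by Theorem B. Hence so does $\mathcal T(V)$. Let $N$ be its level.

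For simple $M$ and homogeneous $a$, the representation $W_{Z_M(a)}$ is a subquotient of $\mathcal T(V)$, so its level divides $N$. Theorem B gives $Z_M(a)\in\mathcal Q(\Gamma(N))$. The general case follows by additivity in $M$ and $a$. ∎

The next proposition identifies $\mathcal T(V)^*$ with a quotient of the monodromy representation. It is stated in [SYZ, Theorem 5.6] for rational $C_2$-cofinite $V$.

**Proposition 6.1.** *For every quasi-lisse $V$, the representation $\mathcal B(V)$ is dual to the monodromy representation of $C$ on $\{\Delta\ne0\}\subset\operatorname{Spec}\mathcal M$.*

*Proof.* The map $(\tau,\lambda)\mapsto(\lambda^4E_4,\lambda^6E_6)$ is a Galois covering $\mathbb H\times\mathbb C^\times\to\{\Delta\neq0\}$. Its group $\Gamma$ acts by $(\tau,\lambda)\mapsto(\gamma\tau,\lambda/J)$. The connection is defined by the weight operator and by $D$. The corresponding vector fields pull back to
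$$\lambda\partial_\lambda,\qquad \lambda^2\big(q\partial_q-\tfrac1{12}E_2\,\lambda\partial_\lambda\big).$$
So the horizontal sections of the dual of the pulled-back bundle are exactly the maps $m\mapsto\lambda^k\phi(m)$, for $m\in C_k$, with $\phi\in\mathcal B(V)$. The pulled-back local system is trivial by [SYZ, Theorem 4.4]. Hence these sections form the dual of a fibre. Deck transformations act on them by $\phi\mapsto\phi\gamma$. ∎

## 7. The restriction to $\mathcal T(V)$ is necessary

**Proposition 7.1.** *There is a $C_2$-cofinite vertex operator algebra $V$ of CFT type for which $\mathcal B(V)$ does not have congruence type.*

*Proof.* Let $U=L_{18}(\mathfrak{sl}_2)$, of central charge $27/10$. Its simple modules $L(\mu)$, for $0\le\mu\le18$, have lowest weights $\mu(\mu+2)/80$. In particular $L(8)$ has lowest weight 1. Let $V=U\oplus L(8)$ be the extension in which $L(8)$ is a square-zero ideal. It is of CFT type. It is $C_2$-cofinite because $U$ and $L(8)$ are.

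By the fusion rules [FZ], the space of intertwining operators of type $\binom{L(\mu)}{L(8)\ L(\mu)}$ is one-dimensional for $4\le\mu\le14$ and zero otherwise. For these $\mu$, let $o_\mu(w)$ be the weight-preserving mode of a nonzero such operator, and put
$$\phi_\mu(u+w)=\operatorname{tr}_{L(\mu)}o_\mu(w)\,q^{L_0-9/80}\qquad(u\in U,\ w\in L(8)).$$
By [Mi2, Hu], these traces satisfy the defining identities of a block for the action of $U$, and their span $X$ is stable under $\Gamma$. The remaining relations of $C$, with $a\in L(8)$ and $b\in U$, follow from skew-symmetry, since $\wp$ is even and $\phi_\mu$ kills the image of $L_{[-1]}$. Thus $X\subset\mathcal B(V)$.

Each $\phi_\mu$ is nonzero. Indeed, by [FZ], the restrictions of the $o_\mu(w)$ to the lowest weight space of $L(\mu)$ form a nonzero bimodule over Zhu's algebra of $U$. That space is simple, so these restrictions include the identity.

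Put $\zeta=e^{2\pi i/80}$. Then $T$ acts on $\phi_\mu$ by $\zeta^{(\mu+1)^2-10}$. In particular, $\mu=5$ gives the eigenvalue $\zeta^{26}$.

Suppose that $X$ has congruence type, of level $N$. Choose $b\equiv3\pmod{80}$ prime to $N$. The elements $T$ and $T^{b^2}$ are conjugate in $SL_2(\mathbb Z/N)$. So $\zeta^{26\cdot9}=\zeta^{-6}$ is also an eigenvalue of $T$ on $X$. This requires $(\mu+1)^2\equiv4\pmod{80}$ for some $4\le\mu\le14$. But the squares of $5,\dots,15$ modulo 80 are
$$25,\ 36,\ 49,\ 64,\ 1,\ 20,\ 41,\ 64,\ 9,\ 36,\ 65 .$$
So $X$ does not have congruence type, and neither does $\mathcal B(V)$. ∎
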